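\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\def\Gg{{\mathfrak g}}
\def\GS{{\mathfrak S}}
\def\BA{{\mathbb A}}
\def\BC{{\mathbb C}}
\def\BN{{\mathbb N}}
\def\BP{{\mathbb P}}
\def\BQ{{\mathbb Q}}
\def\BR{{\mathbb R}}
\def\BZ{{\mathbb Z}}
\def\Gm{{\mathbb G}_m}
\def\CB{{\mathcal B}}
\def\CI{{\mathcal I}}
\def\CJ{{\mathcal J}}
\def\CK{{\mathcal K}}
\def\CL{{\mathcal L}}
\def\CM{{\mathcal M}}
\def\CN{{\mathcal N}}
\def\Dre{\Delta^+_{\rm re}}
\def\RG{{\rm R}\varGamma}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rank}{rank}

\title{Periodic Kazhdan-Lusztig polynomials and\\
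quantum affine algebras at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the characters of the irreducible highest weight modules over
untwisted quantum affine algebras at odd roots of unity, for all integral
highest weights whose shifted level is prime to the order of the root of
unity. The answer is given by Kazhdan-Lusztig polynomials attached to the
double affine Weyl group. We realize these polynomials by Hodge modules on
configuration spaces, and deduce their positivity.
\end{abstract}

\section{Introduction}

The irreducible characters of a quantum group of finite type at a root of unity
are governed by Kazhdan-Lusztig polynomials of the affine Weyl group. This was
conjectured by Lusztig~\cite{L2}. It was proved by combining the equivalence of
Kazhdan-Lusztig~\cite{KL2} with the character formula of
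Kashiwara-Tanisaki~\cite{KT1} for affine Lie algebras. For baby Verma modules
the relevant polynomials are the periodic ones of Lusztig~\cite{L1}, and
singular weights lead to parabolic polynomials. Behind these results lies the
geometry of Schubert varieties. Kashiwara-Tanisaki~\cite{KT3} showed that the
parabolic polynomials and their inverses describe both the stalks of the
irreducible Hodge modules and the composition factors of the standard ones.

If the quantum group is itself of affine type, the affine Weyl group has to be
replaced by the double affine Weyl group. The theory of Coxeter groups does not
apply to it, and no Kac-Moody flag manifold is available. At generic $q$ one has
the non-critical character formula for affine Lie algebras~\cite{KT2}. At roots
of unity the center and the bilinear forms were studied by Beck-Kac~\cite{BK}
and Damiani~\cite{D1}, and the modules of level one by Chari-Jing~\cite{CJ} and
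Brundan-Kleshchev~\cite{BrK}. To our knowledge there has been no general
character formula. The purpose of this paper is to prove one.

Let $\Gg$ be an untwisted affine Lie algebra with simple roots $\alpha_i$
$(i\in I)$, where $0\in I$ is the affine vertex. Let $W$ be the Weyl group,
$\Dre$ the set of positive real roots, $\delta$ the null root, and $h^\vee$ the
dual Coxeter number. Set $\Gamma=\bigoplus\BZ\alpha_i$ and
$\Gamma^+=\bigoplus\BN\alpha_i$, and write $|v|$ for the height of
$v\in\Gamma$. The invariant form is normalized by $(\beta,\beta)=2$ for short
real roots, and $\rho$ satisfies $2(\rho,\alpha_i)=(\alpha_i,\alpha_i)$. We fix
an odd integer $\ell\geq3$, prime to $3$ in type $G_2^{(1)}$, and a primitive
$\ell$-th root of unity $\zeta$. An integral weight of level $k$ is called
\emph{non-critical} if
\[
\gcd(k+h^\vee,\ell)=1 .
\]
When $\ell$ is a prime, this excludes one residue class of levels.

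Let $U_\zeta$ be the algebra given by the usual generators $E_i,F_i,K_i^{\pm1}$
and relations at $q=\zeta$. For an integral weight $\mu$ let $L(\mu)$ be the
irreducible weight-graded $U_\zeta$-module with highest weight $\mu$. The $F_i$
act on it through the Nichols algebra $\CB$, and $L(\mu)$ is a quotient of the
baby Verma module $Z(\mu)$, which is free of rank one over $\CB$. The character
of $Z(\mu)$ is an explicit product (see \S~\ref{sec:QA}).

For $v=\sum v_i\alpha_i\in\Gamma^+$ let $X_v$ be the space of configurations on
$\BA^1$ having $v_i$ points of color $i$. Let $X_v^\times$ be the open set where
no point is at the origin, and let $0\in X_v$ be the configuration where all of
them are. The pair $(\zeta,\mu)$ defines a local system of rank one on a dense
open subset of $X_v$ (see \S~\ref{sec:CS}). We denote by $\CL^\mu_v$ its
intersection cohomology Hodge module, and by $\CM^\mu_v$ the extension by zero
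of $\CL^\mu_v|_{X_v^\times}$. The following result is due to
Bezrukavnikov-Finkelberg-Schechtman~\cite[Part II]{BFS}, where the symmetric
integral form on $\Gamma$ is arbitrary (see also Kapranov-Schechtman~\cite{KS}).

\begin{theorem}\label{thm:BFS}
For an integral weight $\mu$, $v\in\Gamma^+$ and $j\in\BZ$ we have
\[
\dim H^{-j}(\CL^\mu_v)_0=\dim\Tor_j^{\CB}(\BC,L(\mu))_{\mu-v}.
\]
In particular,
$\ch L(\mu)=\sum_{v}\chi\bigl((\CL^\mu_v)_0\bigr)\ch Z(\mu-v)$.
\end{theorem}

The problem is thus to compute these stalks. In \S~\ref{sec:KL} we write down a
matrix $\Theta$ with entries in $\BZ[t,t^{-1}]$, indexed by weights. It is an
ordered product of explicit factors, one for each positive real root, and it
plays the role of the matrix of $R$-polynomials for $W\ltimes\ell\Gamma$. The
Kazhdan-Lusztig recursion attaches to $\Theta$ two mutually inverse matrices of
polynomials
\[
P_{\mu,\nu}(t)=\sum_{j\geq0}P_{\mu,\nu,j}\,t^{-j},\qquad
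Q_{\mu,\nu}(t)=\sum_{j\geq0}Q_{\mu,\nu,j}\,(-t)^{-j}.
\]
The main results are as follows.

\begin{theorem}\label{thm:geom}
Let $\mu$ be a non-critical integral weight and let $v\in\Gamma^+$.
\begin{itemize}
\item[\rm(i)] The Hodge structure $H^{-j}(\CL^\mu_v)_0$ is pure of weight
$|v|-j$, and its dimension is $Q_{\mu,\mu-v,j}$.
\item[\rm(ii)] The perverse sheaf underlying $\Gr^W_{|v|-j}\CM^\mu_v$ is the
direct sum of the $\CL^{\mu-w}_{v-w}$ $(0\leq w\leq v)$ with multiplicities
$P_{\mu,\mu-w,j}$. Here $X_{v-w}$ is embedded in $X_v$ by adding points at the
origin.
\end{itemize}
In particular, all $P_{\mu,\nu,j}$ and $Q_{\mu,\nu,j}$ are non-negative.
\end{theorem}

\begin{theorem}\label{thm:char}
Let $\mu$ be a non-critical integral weight. Then
\[
\ch L(\mu)=\sum_{\nu\leq\mu}Q_{\mu,\nu}(1)\ch Z(\nu),\qquad
[Z(\mu):L(\nu)]=P_{\mu,\nu}(1),
\]
and $\dim\Tor_j^\CB(\BC,L(\mu))_\nu=Q_{\mu,\nu,j}$.
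\end{theorem}

For $\ell$-restricted dominant $\mu$, the module $L(\mu)$ is also the
irreducible integrable module over Lusztig's form with divided powers
(Lemma~\ref{lem:res}). So Theorem~\ref{thm:char} is the analogue of Lusztig's
character formula in affine type. The proof also applies to quantum groups of
finite type, and gives a formula for finite-dimensional Nichols algebras of
diagonal type (Remark~\ref{rem:general}). We do not treat the levels with
$\gcd(k+h^\vee,\ell)>1$, the twisted types, or the indefinite types.

The first half of the proof follows the pattern of \cite{KL1} and \cite{KT3}.
Purity and duality reduce the problem to finding the weights of
$H^*_c(X_v^\times,\CL^\mu_v)$; a similar local-global relation for these sheaves
is used by Sawin~\cite{Sa}. These weights form a matrix $R$, and the new part is
the proof that $R=\Theta$. We factor $R$ according to slopes, as in
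Reineke~\cite{R}. We show that each entry of each factor comes from the fiber
functor for perverse sheaves on $\Gm$ used by Katz~\cite{Ka}. The dimension of
this space does not change when the weight is moved to a general point of a
wall, and there it is at most one. Only its Hodge weight is then unknown, and
this is forced by the duality relation $R\overline R=1$.

Ordered products over roots occur in Dyer's formula for
$R$-polynomials~\cite{Dy}. Corrections coming from singular roots occur in the
bar involution of Leclerc-Thibon~\cite{LT}. Double affine $R$-polynomials for
the Bruhat order of $p$-adic loop groups were studied by Muthiah~\cite{M} and
H\'ebert-Philippe~\cite{HP}. Our order is the periodic one, and we make no
comparison with their polynomials.

\section{Kazhdan-Lusztig polynomials}\label{sec:KL}

Let $\Lambda$ be a coset of $\Gamma$ in the space of weights. We write
$\nu\leq\mu$ if $\mu-\nu\in\Gamma^+$. We work in the ring of matrices
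$M=(M_{\mu,\nu})_{\mu,\nu\in\Lambda}$ over $\BZ[t,t^{-1}]$ such that
$M_{\mu,\nu}=0$ unless $\nu\leq\mu$. The \emph{component} $M_v$ consists of the
entries with $\mu-\nu=v$, and $M$ is \emph{unitriangular} if $M_0=1$. The
substitution $t\mapsto t^{-1}$ gives a ring automorphism $M\mapsto\overline M$.

Choose a homomorphism $\vartheta:\Gamma\to\BR$ such that the
$\vartheta(\alpha_i)$ are linearly independent over $\BQ$. The \emph{slope} of
$v\in\Gamma^+\setminus\{0\}$ is $\sigma(v)=\vartheta(v)/|v|$. Two elements have
the same slope only if they are proportional. Hence the slope defines a total
order $\prec$ on the set of primitive elements of $\Gamma^+$. This set contains
$\Dre$ and $\delta$.

By induction on the height, every unitriangular $R$ has a unique factorization
\begin{equation}\label{eq:fact}
R=\prod_\beta R^\beta ,
\end{equation}
where $\beta$ runs through the primitive elements, increasing from left to
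right, and $R^\beta$ is unitriangular with components only in $\BN\beta$.

\begin{lemma}[cf.\ Reineke~\cite{R}]\label{lem:Rei}
For $0\neq v\in\BN\beta$ we have
\[
(R^\beta)_v=\sum(-1)^{r-1}R_{v^1}\cdots R_{v^r}.
\]
The sum is over the sequences of nonzero elements of $\Gamma^+$ with
$v^1+\dots+v^r=v$ and $\sigma(v^1+\dots+v^p)<\sigma(v)$ for all $p<r$.
\end{lemma}

\begin{proof}
Write \eqref{eq:fact} as $R=R^{<}R^\beta R^{>}$. Set
$U=\sum(-1)^rR_{v^1}\cdots R_{v^r}$, summed over $r\geq0$ and the sequences all
of whose partial sums have slope $<\sigma(\beta)$. The components of $UR$ of
slope $<\sigma(\beta)$ cancel. So $UR^<=(UR)(R^\beta R^>)^{-1}$ has no such
component. On the other hand, all components of $UR^<-1$ have slope
$<\sigma(\beta)$. Thus $UR^<=1$ and $UR=R^\beta R^>$. Now take the component
$v$.
\end{proof}

For the rest of this section $\Lambda$ consists of non-critical integral
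weights. For $\beta\in\Dre$ set
$\langle\mu,\beta\rangle=2(\mu+\rho,\beta)/(\beta,\beta)$, and let
$n_\beta(\mu)\in\{0,\dots,\ell-1\}$ be its residue modulo $\ell$. The
\emph{affine reflections}
\[
s_{\beta,m}:\mu\longmapsto\mu-(\langle\mu,\beta\rangle-m\ell)\beta
\qquad(\beta\in\Dre,\ m\in\BZ)
\]
generate the double affine Weyl group $W\ltimes\ell\Gamma$, and they form a set
stable under conjugation. We call $\beta$ \emph{singular} for $\mu$ if
$n_\beta(\mu)=0$. Since $k+h^\vee$ is invertible modulo $\ell$, every
$\mu\in\Lambda$ has infinitely many singular roots. So the situation is always
parabolic, with an infinite stabilizer.

Let $\epsilon_\beta(\gamma)\in\{0,\pm1\}$ be the sign of
$\sigma(\gamma)-\sigma(\beta)$, and let $s_\beta\in W$ be the linear reflection.
We set
\begin{equation}\label{eq:kappa}
\kappa_\beta(\mu)=
\sum_{\gamma\in\Dre,\ s_\beta\gamma<0,\ n_\gamma(\mu)=0}\epsilon_\beta(\gamma).
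\end{equation}
This is a finite sum. Define a unitriangular matrix $\Theta^\beta$ as follows.
If $n=n_\beta(\mu)\neq0$ and $j\geq0$, then
\begin{equation}\label{eq:Theta}
\begin{aligned}
\Theta^\beta_{\mu,\,\mu-(n+j\ell)\beta}&=(t^{-1}-t)\,t^{2j+\kappa_\beta(\mu)},\\
\Theta^\beta_{\mu,\,\mu-(j+1)\ell\beta}&=-(t^{-1}-t)\,t^{2j+1}.
\end{aligned}
\end{equation}
All other entries off the diagonal are zero. Finally we set
\[
\Theta=\prod_{\beta\in\Dre}\Theta^\beta\qquad\text{(in increasing order)}.
\]

\begin{theorem}\label{thm:def}
The matrix $\Theta$ does not depend on $\vartheta$, and
$\Theta\overline\Theta=1$. There is a unique unitriangular matrix $Q$ such that
\begin{equation}\label{eq:KL}
\overline Q=Q\Theta,\qquad
Q_{\mu,\nu}\in t^{-1}\BZ[t^{-1}]\quad\text{for }\nu<\mu.
\end{equation}
\end{theorem}

We set $P=Q^{-1}$. The uniqueness of $Q$ is clear, because \eqref{eq:KL}
expresses $\overline Q_{\mu,\nu}-Q_{\mu,\nu}$ through the $Q_{\mu,\xi}$ with
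$\nu<\xi\leq\mu$. This is also the algorithm for computing $Q$. The other
assertions will be proved in \S~\ref{sec:F}. For this we need a characterization
of $\Theta$.

For $\beta\in\Dre$ let $S^\beta$ be the matrix whose only nonzero entries are
$S^\beta_{\mu,\mu-n\beta}=1$ for $n=n_\beta(\mu)\neq0$. For the other primitive
$\beta$ let $S^\beta=0$. Set
\begin{equation}\label{eq:A}
A^\beta=S^\beta(1+S^\beta)^{-1}.
\end{equation}
If $n=n_\beta(\mu)\neq0$, then $n_\beta(\mu-n\beta)=\ell-n$. Hence for
$\beta\in\Dre$ we have
\begin{equation}\label{eq:BT}
A^\beta=B^\beta-T^\beta ,
\end{equation}
where $B^\beta_{\mu,\mu-N\beta}=1$ for $N>0$ with
$N\equiv\langle\mu,\beta\rangle\pmod\ell$, where $T^\beta_{\mu,\mu-N\beta}=1$ for
$N>0$ with $N\equiv0\pmod\ell$, and all other entries vanish.

\begin{lemma}\label{lem:Hur}
Let $\beta\in\Dre$ and $\nu=\mu-N\beta$ with $N>0$. The $(\mu,\nu)$-entry of
\[
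\Sigma=\sum_{\gamma\prec\gamma'}[A^\gamma,A^{\gamma'}]
\]
is $\kappa_\beta(\mu)$ if $N\equiv\langle\mu,\beta\rangle\pmod\ell$, and is $0$
otherwise.
\end{lemma}

\begin{proof}
Translations by $\ell\Gamma$ preserve all residues $n_\gamma$. So the $T^\gamma$
commute with each other and with the $B^{\gamma'}$, and we may replace $A^\gamma$
by $B^\gamma$ in $\Sigma$.

Let $\Omega$ be the set of pairs $(r,r')$ of affine reflections with distinct
roots $\gamma,\gamma'$ such that $r'r\mu=\nu$. For such a pair we have
$r\mu=\mu-n\gamma$ and $N\beta=n\gamma+n'\gamma'$ with integers $n,n'$. In
particular, the pair is determined by $(\gamma,\gamma')$. Write
$\epsilon=\epsilon_\beta$. It is the sign of a linear form vanishing on $\beta$.
Hence $n,n'>0$ if and only if $\epsilon(\gamma)\epsilon(\gamma')=-1$. We have
$n=0$ if and only if $\gamma'=\beta$, and $n'=0$ if and only if $\gamma=\beta$.
In the remaining cases $\epsilon(\gamma)=\epsilon(\gamma')$. Set
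\[
f(r,r')=\tfrac12\bigl(\epsilon(\gamma')-\epsilon(\gamma)\bigr).
\]
Then $\Sigma_{\mu,\nu}$ is the sum of $f$ over the pairs with $nn'\neq0$.

The map $(r,r')\mapsto(r',r'rr')$ permutes $\Omega$. Along an orbit the pairs of
roots have the form $(\gamma_j,\gamma_{j+1})$, so the sum of $f$ telescopes. It
is zero on a finite orbit. On an infinite orbit the $\gamma_j$ are pairwise
distinct, because $s_{\gamma_{j+1}}s_{\gamma_j}$ is independent of $j$. All but
finitely many $\gamma\in\Dre$ satisfy $\epsilon(\gamma)=\epsilon(\delta)$. So the
sum is finite and equal to zero in this case too.

It remains to consider the pairs with $nn'=0$. They exist only if an affine
reflection $r_0$ with root $\beta$ sends $\mu$ to $\nu$, that is, if
$N\equiv\langle\mu,\beta\rangle$. They are then the pairs $(r,r_0)$ with
$r\mu=\mu$, one for each singular root $\gamma\neq\beta$, and their successors
$(r_0,r_0rr_0)$. The linear form above takes the same value on $\gamma$ and on
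$s_\beta\gamma$. So such a pair and its successor together contribute $0$ if
$s_\beta\gamma>0$, and $-\epsilon(\gamma)$ if $s_\beta\gamma<0$. Since the total
on each orbit is zero, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:char}
Let $R$ be unitriangular with $R\overline R=1$. Assume that there are integers
$e_{\mu,\nu}$ such that its factors satisfy
\begin{equation}\label{eq:mono}
R^\beta_{\mu,\nu}=(t^{-1}-t)\,A^\beta_{\mu,\nu}\,t^{e_{\mu,\nu}}
\qquad\text{for all primitive $\beta$ and all $\nu<\mu$.}
\end{equation}
Then $R=\Theta$.
\end{proposition}

\begin{proof}
Set $A=\sum_\beta A^\beta$ and $E_{\mu,\nu}=A_{\mu,\nu}e_{\mu,\nu}$. With
$t=\exp h$ we have
\[
R=1-2hA+h^2\Bigl(4\sum_{\gamma\prec\gamma'}A^\gamma A^{\gamma'}-2E\Bigr)+O(h^3).
\]
The coefficient of $h^2$ in $R\overline R=1$ gives
\begin{equation}\label{eq:E}
E=2\sum_{\gamma\prec\gamma'}A^\gamma A^{\gamma'}-A^2
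=\sum_{\gamma\prec\gamma'}[A^\gamma,A^{\gamma'}]-\sum_\gamma(A^\gamma)^2 .
\end{equation}
Suppose $A^\beta_{\mu,\nu}\neq0$. Then $((S^\beta)^j)_{\mu,\nu}=1$ for a unique
$j\geq1$. The $(\mu,\nu)$-entries of $A^\beta$ and $-(A^\beta)^2$ are
$(-1)^{j-1}$ and $(-1)^{j-1}(j-1)$. By \eqref{eq:E} and Lemma~\ref{lem:Hur} we
get $e_{\mu,\nu}=j-1+\kappa_\beta(\mu)$ for odd $j$, and $e_{\mu,\nu}=j-1$ for
even $j$. This is \eqref{eq:Theta}.
\end{proof}

\begin{example}
Take type $A_1^{(1)}$, $\ell=3$ and $\mu=0$. For $0<v\leq3\delta$ the recursion
gives $Q_{0,-\alpha_i}=-t^{-1}$, $Q_{0,-3\alpha_i}=t^{-2}$,
$Q_{0,-3\delta}=2t^{-2}$, and zero for the other $v$. At $t=1$ these are the
coefficients of $1/\ch\CB$ given by Proposition~\ref{prop:Hilb} below, as
Theorem~\ref{thm:char} requires for the trivial module.
\end{example}

\section{Quantum affine algebras}\label{sec:QA}

The Nichols algebra $\CB$ is the quotient of the free algebra on the $F_i$ by
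the radical of Lusztig's bilinear form~\cite[1.2]{L3} specialized at $q=\zeta$.
We have $\ch Z(\mu)=e^\mu\ch\CB$. Define integers $m_\gamma$ by
\begin{equation}\label{eq:m}
\ch\CB=\prod_{\gamma\in\Gamma^+\setminus\{0\}}(1-e^{-\gamma})^{-m_\gamma}.
\end{equation}
The following is a consequence of the known PBW theory.

\begin{proposition}\label{prop:Hilb}
We have
\[
\ch\CB=\prod_{\beta\in\Dre}\frac{1-e^{-\ell\beta}}{1-e^{-\beta}}\,
\prod_{n\geq1}(1-e^{-n\delta})^{-r_n},
\]
where
$r_n=\rank\bigl(\zeta^{n(\alpha_i,\alpha_j)}-\zeta^{-n(\alpha_i,\alpha_j)}
\bigr)_{i,j\in I\setminus\{0\}}$. In particular, $m_{n\delta}=0$ if $\ell$
divides $n$.
\end{proposition}

\begin{proof}
Let $\mathcal O$ be the local ring of $\BC[q]$ at $q=\zeta$. We use two facts.

First, the $\mathcal O$-subalgebra of $U_q^-(\Gg)$ generated by the $F_i$ has as
a basis the ordered monomials in Beck's root vectors $F_\beta$
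$(\beta\in\Dre)$ and $F_{n\delta,i}$ $(n\geq1,\ i\neq0)$. See \cite{Be},
\cite{BK}, \cite{D1}.

Second, in this basis and the corresponding basis of $U^+_q(\Gg)$, the canonical
pairing is a tensor product of pairings, one for each real root and one for each
$n\delta$; see \cite{D2}. Up to units of $\mathcal O$, the factor for $\beta$ is
diagonal with entries $[a]_{q_\beta}!$ $(a\geq0)$, where
$q_\beta=q^{(\beta,\beta)/2}$. The factor for $n\delta$ is the pairing induced on
the symmetric algebra by the matrix
$(q^{n(\alpha_i,\alpha_j)}-q^{-n(\alpha_i,\alpha_j)})_{i,j\neq0}$, with its rows
and columns rescaled by units.

The dimension of a weight space of $\CB$ is the rank of this pairing at
$q=\zeta$. Since $[a]_{q_\beta}!$ vanishes there exactly for $a\geq\ell$, the
formula follows.
\end{proof}

The next lemma is proved as in finite type \cite[\S7]{L2}. It is not used in the
proofs of the main theorems.

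\begin{lemma}\label{lem:res}
Assume $0\leq2(\mu,\alpha_i)/(\alpha_i,\alpha_i)<\ell$ for all $i$. Let $L$ be
the irreducible module with highest weight $\mu$ over Lusztig's form at
$q=\zeta$. Then $L\cong L(\mu)$ as a $U_\zeta$-module.
\end{lemma}

\begin{proof}
Let $\mathfrak u$ be the algebra generated by the $F_i$, and let $x$ be the
highest weight vector. Then $F_i^{(\ell)}x=0$. For $j\neq i$ the element
$F_i^{(\ell)}F_j$ is a linear combination of the
${\rm ad}(F_i^{(n)})(F_j)\,F_i^{(\ell-n)}$ with $0\leq n\leq-a_{ij}<\ell$. The
terms with $n>0$ lie in $\mathfrak u$. Hence $\mathfrak ux$ is stable under the
$F_i^{(\ell)}$, and so $L=\mathfrak ux$. Thus $L$ is a highest weight
$U_\zeta$-module with a non-degenerate contravariant form.
\end{proof}

\section{Hodge modules}\label{sec:HM}

We use the mixed Hodge modules of M.~Saito~\cite{S} with coefficients in a
sufficiently large cyclotomic field $K$, that is, rational Hodge modules with an
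action of $K$. Ranks, dimensions and tensor products are taken over $K$. A local
system with finite monodromy is regarded as a variation of type $(0,0)$. It is
self-dual over $\BQ$.

For a complex $V$ of mixed Hodge structures we set
\[
[V]=\sum_{j,k}(-1)^j\dim\Gr^W_kH^j(V)\,t^k,\qquad
\dim V=\sum_j\dim H^j(V).
\]
The polynomial $[V]$ is additive on distinguished triangles and multiplicative
on tensor products. Its value at $t=1$ is the Euler characteristic $\chi(V)$.

A \emph{Kummer sheaf} is a local system of rank one with finite monodromy on a
torus. Let $j_0:\Gm\to\BA^1$ and $j_\infty:\Gm\to\BP^1\setminus\{0\}$ be the
inclusions. For a complex $\CK$ of Hodge modules on $\Gm$ set
\[
\omega(\CK)=\RG_c(\BP^1\setminus\{0\},j_{\infty*}\CK)=\RG(\BA^1,j_{0!}\CK).
\]
There is a distinguished triangle
\begin{equation}\label{eq:tri}
\RG_c(\Gm,\CK)\longrightarrow\omega(\CK)\longrightarrow
(j_{\infty*}\CK)_\infty\overset{+1}{\longrightarrow}.
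\end{equation}

\begin{lemma}[cf.\ Katz~\cite{Ka}]\label{lem:Katz}
We have $\chi(\omega(\CK))=\chi(\RG_c(\Gm,\CK))$. For all but finitely many
Kummer sheaves $\CJ$ we have
$\dim\omega(\CK)=\dim\RG_c(\Gm,\CK\otimes\CJ)$.
\end{lemma}

\begin{proof}
The last term of \eqref{eq:tri} is the cohomology of a circle with locally
constant coefficients. This gives the first assertion.

By Artin's vanishing theorem, applied to the two expressions for $\omega$, this
functor sends perverse sheaves to complexes concentrated in degree $0$. Hence
$\dim H^j\omega(\CK)$ is the Euler characteristic of the $j$-th perverse
cohomology sheaf of $\CK$. This is unchanged by tensoring with $\CJ$. Finally,
the last term of \eqref{eq:tri} vanishes for $\CK\otimes\CJ$ as soon as $1$ is
not an eigenvalue of its monodromy at $\infty$.
\end{proof}

\section{Configuration spaces}\label{sec:CS}

From now on a weight $\mu$ is only required to satisfy $(\mu,\alpha_i)\in\BQ$.
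Write $\zeta=\exp(\pi\sqrt{-1}\,\varepsilon)$ with $0\neq\varepsilon\in\BQ$.

Let $v\in\Gamma^+$. Take a set $J$ having $v_i$ elements of color $i$, and let
$\alpha_a$ denote the simple root given by the color of $a\in J$. Let $\GS_v$ be
the group of color preserving permutations of $J$. Then $X_v=\BA^J/\GS_v$ and
$X_v^\times=\Gm^J/\GS_v$. Consider the multivalued function
\[
\Phi^\mu_v=\prod_ax_a^{-\varepsilon(\mu,\alpha_a)}
\prod_{a<b}(x_a-x_b)^{\varepsilon(\alpha_a,\alpha_b)} .
\]
On the open subset of $X_v^\times$ where the points are distinct, let $\CI^\mu_v$
be the following local system of rank one. Its monodromy along a loop is
$\exp(\sqrt{-1}\,\Delta\arg\Phi^\mu_v)$ times the sign of the permutation of the
points. By definition $\CL^\mu_v$ is the intermediate extension of
$\CI^\mu_v[|v|]$ to $X_v$. It is pure of weight $|v|$. The inclusion of
$X_v^\times$ is affine, so $\CM^\mu_v$ is also a Hodge module. Note that
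$\CL^0_v$ is invariant under translations of $\BA^1$.

The function $\Phi^\mu_v$ is homogeneous of degree
\begin{equation}\label{eq:c}
c^\mu_v=\tfrac\varepsilon2\bigl((v,v)-2(\mu+\rho,v)\bigr),
\qquad\text{and}\qquad c^\mu_{v'+v''}=c^\mu_{v'}+c^{\mu-v'}_{v''}.
\end{equation}
For a decomposition $J=J'\sqcup J''$ of type $v=v'+v''$ we have, up to a
constant,
\begin{equation}\label{eq:Phi}
\Phi^\mu_v=\Phi^\mu_{v'}\,\Phi^{\mu-v'}_{v''}
\prod_{a\in J',\,b\in J''}(1-x_a/x_b)^{\varepsilon(\alpha_a,\alpha_b)} .
\end{equation}

Let $V^\mu_v$ be the stalk of $\CL^\mu_v$ at $0$. On any coset of $\Gamma$ we
define unitriangular matrices by
\[
\mathsf Q_{\mu,\mu-v}=t^{-|v|}[V^\mu_v],\qquad
R_{\mu,\mu-v}=t^{-|v|}[\RG_c(X_v^\times,\CL^\mu_v)],\qquad
\mathsf P=\mathsf Q^{-1}.
\]

\begin{proposition}\label{prop:KL}
\begin{itemize}
\item[\rm(i)] $H^{-j}(V^\mu_v)$ is pure of weight $|v|-j$. For $v\neq0$ it
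vanishes unless $j>0$. Moreover $\RG_c(X_v,\CL^\mu_v)$ is dual to
$V^\mu_v(|v|)$.
\item[\rm(ii)] $\overline{\mathsf Q}=\mathsf QR$. In particular,
$R\overline R=1$.
\item[\rm(iii)] The composition factors of $\CM^\mu_v$ have the form
$H\otimes\CL^{\mu-w}_{v-w}$ with $H$ a pure Hodge structure. The coefficient of
$t^{-j}$ in $\mathsf P_{\mu,\mu-w}$ is the multiplicity of $\CL^{\mu-w}_{v-w}$ in
the perverse sheaf underlying $\Gr^W_{|v|-j}\CM^\mu_v$. In particular,
$\mathsf P_{\mu,\nu}\in t^{-1}\BN[t^{-1}]$ for $\nu<\mu$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) The dilations contract $X_v$ to $0$, and $\CL^\mu_v$ is equivariant under a
finite cover of $\Gm$. Hence $V^\mu_v=\RG(X_v,\CL^\mu_v)$. The left side has
weights $\leq|v|$ and the right side has weights $\geq|v|$. This proves purity.
The vanishing is the support condition for an intermediate extension, and the
last assertion is Poincar\'e duality.

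(ii) Stratify $X_v$ by the part $w$ of the configuration lying at the origin.
The stratum is a copy of $X^\times_{v-w}$. The map
$X_w\times X^\times_{v-w}\to X_v$ is \'etale where the two configurations are
disjoint. On this open set the last factor of \eqref{eq:Phi} defines a local
system without singularities, which is trivial on $\{0\}\times X_{v-w}^\times$.
So the restriction of $\CL^\mu_v$ to the stratum is
$V^\mu_w\otimes\CL^{\mu-w}_{v-w}$. In the Grothendieck group of Hodge modules on
$X_v$ we obtain
\begin{equation}\label{eq:Groth}
\CL^\mu_v=\sum_{0\leq w\leq v}V^\mu_w\otimes\CM^{\mu-w}_{v-w}.
\end{equation}
Now apply $\RG_c$ and use (i).

(iii) Inverting \eqref{eq:Groth} gives
$\CM^\mu_v=\sum_wH_w\otimes\CL^{\mu-w}_{v-w}$, where $H_w$ is a virtual Hodge
structure with $t^{-|w|}[H_w]=\mathsf P_{\mu,\mu-w}$. For irreducible $H$ the
Hodge modules $H\otimes\CL^{\mu-w}_{v-w}$ are irreducible and pairwise
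non-isomorphic, since the local systems have rank one. As $\CM^\mu_v$ is a Hodge
module, each $H_w$ is effective.
\end{proof}

Let $Y_v=\Gm^J/\Gm$ for $v\neq0$. Pull $\CI^\mu_v[|v|]$ back to the ordered
configurations, and let $\widetilde\CL^\mu_v$ be its intermediate extension to
$\Gm^J$. It is $\GS_v$-equivariant, and $\CL^\mu_v|_{X^\times_v}$ is the
invariant part of its direct image.

If $c^\mu_v\in\BZ$, then $\widetilde\CL^\mu_v$ is the inverse image of a complex
on $Y_v$, which we denote by the same symbol. In this case we set
\[
C^\mu_v=\RG_c(Y_v,\widetilde\CL^\mu_v)^{\GS_v}.
\]
If $c^\mu_v\notin\BZ$, the monodromy along the $\Gm$-orbits is a scalar different
from $1$. Then $\RG_c(X_v^\times,\CL^\mu_v)$ and $V^\mu_v$ vanish, and we set
$C^\mu_v=0$.

The torsor $\Gm^J\to Y_v$ is trivial, and $\GS_v$ acts trivially on the
cohomology of its fiber. So in both cases
\begin{equation}\label{eq:C}
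R_{\mu,\mu-v}=(t^2-1)t^{-|v|}[C^\mu_v],\qquad
\dim\RG_c(X_v^\times,\CL^\mu_v)=2\dim C^\mu_v .
\end{equation}

Set $\mathsf A=-\frac12\frac{dR}{dt}(1)$, so that
$\mathsf A_{\mu,\mu-v}=-\chi(C^\mu_v)$. The next result is a topological form of
the Shapovalov determinant formula (compare \cite{HY}).

\begin{proposition}\label{prop:Euler}
With $m_\gamma$ as in \eqref{eq:m}, we have
\[
\mathsf A_{\mu,\mu-v}=\sum m_\gamma ,
\]
where the sum is over the pairs $(n,\gamma)$ with $n\geq1$, $v=n\gamma$ and
$c^\mu_v\in n\BZ$.
\end{proposition}

\begin{proof}
We may assume that $c=c^\mu_v$ is an integer. Then $\CL^\mu_v$ is
$\Gm$-equivariant. Set $g_w=\chi(V^0_w)$ and $g=\sum g_we^{-w}$. By
Theorem~\ref{thm:BFS} for the trivial module we have $g=1/\ch\CB$.

Let $N=|v|$, and let $F\subset X_v^\times$ be defined by $\prod x_a=1$. Then
$C^\mu_v$ is the part of $\RG_c(F,\CL^\mu_v)$ invariant under the $N$-th roots of
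unity. By the Lefschetz formula for automorphisms of finite order,
\begin{equation}\label{eq:Lef}
\chi(C^\mu_v)=\frac1N\sum_{\xi^N=1}\int_{F^\xi}
{\rm tr}\bigl(\xi,(\CL^\mu_v)_x\bigr)\,d\chi ,
\end{equation}
where ${\rm tr}$ is the alternating trace.

Let $\xi$ have order $d$. A configuration $x$ is fixed by $\xi$ if and only if
$v\in d\Gamma$ and $x$ is the inverse image of some $y\in X^\times_{v/d}$ under
$z\mapsto z^d$. Let $w_1,\dots,w_r\in\Gamma^+$ be the multiplicities of the
distinct points of $y$. Then $x$ consists of $dr$ clusters. We claim that
\begin{equation}\label{eq:loc}
{\rm tr}\bigl(\xi,(\CL^\mu_v)_x\bigr)=\xi^{c}g_{w_1}\cdots g_{w_r}.
\end{equation}
Near $x$, the function $\Phi^\mu_v$ is the product of the functions $\Phi^0_{w_p}$
of the clusters and a factor without singularities. The latter is homogeneous of
degree $c-d\sum_pc^0_{w_p}$. Accordingly the stalk is the tensor product of
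$\bigotimes_p(V^0_{w_p})^{\otimes d}$ and a line. We may assume that all
$c^0_{w_p}$ are integers, since otherwise both sides of \eqref{eq:loc} vanish.

The element $\xi$ acts by parallel transport along an arc from $1$ to $\xi$. On
the line this gives $\xi^{c-d\sum c^0_{w_p}}=\xi^c$. The transport rotates each
cluster, which has no effect on $V^0_{w_p}$ because $\Gm$ is connected. It also
permutes the $d$ copies of $V^0_{w_p}$ cyclically. When two clusters of type $w$
are exchanged, the sign character in $\CI^\mu_v$ contributes $(-1)^{|w|}$, which
is the sign for exchanging the two shifts $[|w|]$. Hence the copies of
$V^0_{w_p}$ are permuted with the usual Koszul signs. A cyclic permutation has
alternating trace $\chi(V)$ on $V^{\otimes d}$, and \eqref{eq:loc} follows.

The space of ordered $r$-tuples of distinct points of $\Gm$, modulo dilations,
has Euler characteristic $(-1)^{r-1}(r-1)!$. The condition $x\in F$ fixes the
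product of the points of $y$, so it defines an unramified cover of degree $N/d$
of this space. Hence the integral in \eqref{eq:Lef} is $\xi^cN/d$ times the
coefficient of $e^{-v/d}$ in $\log g$. This coefficient is
$-\sum_{v/d=k\gamma}m_\gamma/k$. Putting $n=dk$, we obtain
\[
-\chi(C^\mu_v)=\sum_{v=n\gamma}\frac{m_\gamma}{n}\sum_{\xi^n=1}\xi^c ,
\]
which is the assertion.
\end{proof}

\begin{lemma}\label{lem:A}
On a coset of non-critical integral weights we have
$\mathsf A=\sum_\beta A^\beta$, with $A^\beta$ as in \eqref{eq:A}.
\end{lemma}

\begin{proof}
The condition $c^\mu_{n\gamma}\in n\BZ$ means
$\zeta^{n(\gamma,\gamma)-2(\mu+\rho,\gamma)}=1$. By Proposition~\ref{prop:Hilb}
there are three kinds of $\gamma$ with $m_\gamma\neq0$.

For $\gamma=\beta\in\Dre$ we have $m_\gamma=1$. The condition is
$n\equiv\langle\mu,\beta\rangle\pmod\ell$, because $(\beta,\beta)$ is prime to
$\ell$. These terms give $B^\beta$. For $\gamma=\ell\beta$ we have $m_\gamma=-1$,
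and the condition always holds. These terms give $-T^\beta$. For
$\gamma=d\delta$ the integer $d$ is not divisible by $\ell$, and the condition is
$\zeta^{2d(\mu+\rho,\delta)}=1$. Now $(\mu+\rho,\delta)$ is $k+h^\vee$ times the
ratio of the squared root lengths, so it is prime to $\ell$. Thus the condition
never holds. The lemma follows from \eqref{eq:BT}.
\end{proof}

\section{The factors of $R$}\label{sec:F}

In this section we prove that $R$ satisfies \eqref{eq:mono}. Fix a non-critical
integral weight $\mu$, a primitive element $\beta$, and $0\neq v\in\BN\beta$. If
$c^\mu_v\notin\BZ$, then both sides of \eqref{eq:mono} vanish at $(\mu,\mu-v)$,
by Lemmas~\ref{lem:Rei} and \ref{lem:A} and by \eqref{eq:c}. So we assume
$c^\mu_v\in\BZ$.

Choose a homomorphism $\theta:\Gamma\to\BZ$ such that, for all $0<w\leq v$, the
sign of $\theta(w)$ is that of $\sigma(w)-\sigma(v)$. It is obtained by
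approximating the form $\vartheta-\sigma(v)|\cdot|$ by a rational form vanishing
on $v$, and clearing denominators. Since $\theta(v)=0$, we have an
$\GS_v$-invariant function
\[
\pi=\prod_ax_a^{\theta(\alpha_a)}:Y_v\longrightarrow\Gm .
\]
Set $\CK=(\pi_!\widetilde\CL^\mu_v)^{\GS_v}$. Then $\RG_c(\Gm,\CK)=C^\mu_v$.

\begin{proposition}\label{prop:omega}
We have $R^\beta_{\mu,\mu-v}=(t^2-1)t^{-|v|}[\omega(\CK)]$.
\end{proposition}

\begin{proof}
Write $\widetilde\CL=\widetilde\CL^\mu_v$. Let $j:Y_v\to\overline Y$ be the
smooth projective toric variety of the permutohedron, that is, the Losev-Manin
space~\cite{LM}. Its orbits are indexed by the ordered partitions
$J=J_1\sqcup\dots\sqcup J_r$. If $v^p$ is the type of $J_p$, the orbit is
$O=\prod_pY_{v^p}$.

Choose $a_p\in J_p$. A neighborhood of $O$ is $\BA^{r-1}\times O$, with
coordinates $u_p=x_{a_p}/x_{a_{p+1}}$ $(p<r)$ and $x_a/x_{a_p}$ $(a\in J_p)$. For
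$a\in J_p$ and $b\in J_{p'}$ with $p<p'$, the function $x_a/x_b$ is regular there
and vanishes on $O$. Set
\[
\mu^p=\mu-v^1-\dots-v^{p-1},\qquad c_p=c^{\mu^p}_{v^p},\qquad
k_p=\theta(v^1+\dots+v^p).
\]
By \eqref{eq:Phi}, near $O$ the complex $\widetilde\CL$ is the exterior product
of a complex on $O$ and the Kummer sheaf of $\prod_{p<r}u_p^{c_1+\dots+c_p}$. This
holds up to a local system of rank one which extends across $O$ and is trivial on
$O$. Therefore $(j_*\widetilde\CL)|_O=0$ unless all $c_p$ are integers, and in
that case
\begin{equation}\label{eq:bdry}
(j_*\widetilde\CL)|_O=\RG(\Gm^{r-1},K)\otimes
\bigl(\widetilde\CL^{\mu^1}_{v^1}\boxtimes\dots\boxtimes
\widetilde\CL^{\mu^r}_{v^r}\bigr).
\end{equation}
The stabilizer $\prod_p\GS_{v^p}$ of $O$ acts trivially on $H^*(\Gm^{r-1})$, and
acts on the second factor by the product of the given actions. Note also that
$\pi$ is $\prod_{p<r}u_p^{k_p}$ times an invertible function on $O$.

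Let $\iota=(j,\pi):Y_v\to\overline Y\times\Gm$. Let $\CN$ be the restriction of
$({\rm id}\times j_\infty)_*\iota_!\widetilde\CL$ to
$\overline Y\times\{\infty\}$. By proper base change,
\[
(j_{\infty*}\CK)_\infty=\RG(\overline Y,\CN)^{\GS_v}.
\]
We claim that
\begin{equation}\label{eq:N}
\CN|_O=
\begin{cases}
(j_*\widetilde\CL)|_O&\text{if $r\geq2$ and $k_p<0$ for all $p<r$},\\
0&\text{otherwise.}
\end{cases}
\end{equation}
In the first case $1/\pi$ is regular on $\BA^{r-1}\times O$ and vanishes exactly
on the boundary, so the claim is clear. If no $k_p$ is negative, then $\pi$ is
regular near $O$ and the claim is again clear.

There remains the case where $k_1,\dots,k_{r-1}$ include both a negative and a
non-negative number. The assertion is then local in the analytic topology. After
rescaling one coordinate we may assume that $\pi=\prod u_p^{k_p}$, and we may
ignore the factor $O$. We use the compact neighborhoods $\{|u_p|\leq\eta\}$ of the
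origin and apply proper base change over a punctured disc around $\infty$. It is
then enough to show that, for $z\in\BC^\times$, a Kummer sheaf has no compactly
supported cohomology on
\[
\bigl\{u\ ;\ 0<|u_p|\leq\eta,\ \textstyle\prod u_p^{k_p}=z\bigr\}.
\]
In polar coordinates this set is the product of a compact manifold and the
polyhedron
\[
\bigl\{b\in\BR^{r-1}\ ;\ b_p\geq-\log\eta,\
\textstyle\sum k_pb_p=-\log|z|\bigr\}.
\]
By our assumption on the $k_p$, the polyhedron is empty or unbounded. It is
closed and convex and contains no line. If it is not empty, it is therefore
homeomorphic to a closed half-space. So its compactly supported cohomology
vanishes, and \eqref{eq:N} follows from the K\"unneth formula.

Now stratify $\overline Y$ by its orbits and take $\GS_v$-invariants. From
\eqref{eq:tri}, \eqref{eq:bdry} and \eqref{eq:N} we get
\[
[\omega(\CK)]=\sum(1-t^2)^{r-1}[C^{\mu^1}_{v^1}]\cdots[C^{\mu^r}_{v^r}],
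\]
summed over the sequences in Lemma~\ref{lem:Rei}. The term $r=1$ is the first
term of \eqref{eq:tri}. Multiply by $(t^2-1)t^{-|v|}$, and apply \eqref{eq:C} and
Lemma~\ref{lem:Rei}.
\end{proof}

\begin{proposition}\label{prop:dim}
We have $\dim\omega(\CK)\leq1$.
\end{proposition}

\begin{proof}
For a prime $p$, let $\mu'$ be a weight with
$(\mu',w)=(\mu,w)+\theta(w)/p$ for $w\in\Gamma$. Then
$\Phi^{\mu'}_v=\Phi^\mu_v\,\pi^{-\varepsilon/p}$. So replacing $\mu$ by $\mu'$
tensors $\CK$ with a Kummer sheaf. By Lemma~\ref{lem:Katz}, for $p$ large we have
\begin{equation}\label{eq:gen}
\dim\omega(\CK)=\dim C^{\mu'}_v .
\end{equation}

Restrict all matrices to the finite interval $\{\mu'-w\,;\,0\leq w\leq v\}$, and
identify it with the corresponding interval below $\mu$. For
$w,w'\in\Gamma^+$ with $w+w'\leq v$ we have
\[
c^{\mu'-w}_{w'}=c^{\mu-w}_{w'}-\varepsilon\theta(w')/p .
\]
For $p$ large this is not an integer unless $w'\in\BN\beta$. If $w'\in\BN\beta$,
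it is the same as for $\mu$. Hence Proposition~\ref{prop:Euler} and
Lemma~\ref{lem:A} show that, on the interval below $\mu'$,
\[
\mathsf A=S(1+S)^{-1},\qquad S=S^\beta .
\]

We claim that $\mathsf P=1+t^{-1}S$ on this interval. By
Proposition~\ref{prop:KL} (ii) we have $R=\mathsf P\,\overline{\mathsf P}^{-1}$.
Differentiating at $t=1$ gives the following form of Jantzen's sum formula:
\[
-\frac{d\mathsf P}{dt}(1)=\mathsf A\,\mathsf P(1).
\]
Suppose the claim holds for the components of height $<n$. Since $\mathsf A_0=0$,
the components of height $n$ of the right side are those of $\mathsf A(1+S)=S$.
Thus an entry $\sum_{j\geq1}p_jt^{-j}$ of $\mathsf P$ of height $n$ satisfies
$\sum jp_j=0$ or $1$, according to the corresponding entry of $S$. The $p_j$ are
non-negative by Proposition~\ref{prop:KL} (iii). So the entry is $0$ or $t^{-1}$,
and the claim follows by induction.

Each row of $S$ has at most one nonzero entry, and it equals $1$. Hence the
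perverse sheaf underlying $\CM^{\mu'}_v$ has at most two composition factors.
Moreover, each entry of $\mathsf Q=(1+t^{-1}S)^{-1}$ is zero or of the form
$(-t)^{-j}$. By Proposition~\ref{prop:KL} (i), the compactly supported cohomology
of each composition factor has dimension at most one. Therefore
\[
2\dim C^{\mu'}_v=\dim\RG_c(X_v,\CM^{\mu'}_v)\leq2
\]
by \eqref{eq:C}, and the assertion follows from \eqref{eq:gen}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:def}, \ref{thm:geom} and \ref{thm:char}]
By Lemmas~\ref{lem:Katz} and \ref{lem:A} we have
\[
\chi(\omega(\CK))=\chi(C^\mu_v)=-A^\beta_{\mu,\mu-v}.
\]
By Proposition~\ref{prop:dim}, $[\omega(\CK)]$ is this number times a power of
$t$. So Proposition~\ref{prop:omega} gives \eqref{eq:mono}. We also have
$R\overline R=1$. Proposition~\ref{prop:char} now yields
\[
R=\Theta .
\]
The left side does not involve $\vartheta$. By Proposition~\ref{prop:KL} (i) and
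(ii), the matrix $\mathsf Q$ satisfies \eqref{eq:KL}. This proves
Theorem~\ref{thm:def}, and shows that $Q=\mathsf Q$ and $P=\mathsf P$.
Theorem~\ref{thm:geom} is then Proposition~\ref{prop:KL} (i) and (iii), since
pure Hodge modules are semisimple. Theorem~\ref{thm:char} follows from
Theorems~\ref{thm:BFS} and \ref{thm:geom}.
\end{proof}

\begin{remark}\label{rem:general}
For $\Gg$ of finite type, the same proof gives Theorems~\ref{thm:geom} and
\ref{thm:char} for all integral weights. One omits the terms involving $\delta$,
and all orbits in Lemma~\ref{lem:Hur} are finite.

More generally, take any symmetric integral form on $\Gamma$ and any root of
unity $\zeta$ such that $\CB$ is finite-dimensional. By Heckenberger~\cite{H},
\[
\ch\CB=\prod_\beta\frac{1-e^{-N_\beta\beta}}{1-e^{-\beta}},
\]
where $\beta$ runs through a finite set of primitive elements and $N_\beta$ is
the order of $\zeta^{(\beta,\beta)}$. For these $\beta$, put
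$S^\beta_{\mu,\mu-n\beta}=1$ when $0<n<N_\beta$ and
$\zeta^{n(\beta,\beta)}=\zeta^{2(\mu+\rho,\beta)}$, and let all other entries be
zero. Proposition~\ref{prop:Euler} again gives
$\mathsf A=\sum_\beta S^\beta(1+S^\beta)^{-1}$, and nothing else about the root
system was used to prove \eqref{eq:mono}. Hence $R$ is given by \eqref{eq:fact}
and \eqref{eq:mono}, with the exponents determined by \eqref{eq:E}.
Theorems~\ref{thm:geom} and \ref{thm:char} hold for all integral weights with
this matrix in place of $\Theta$.
\end{remark}

\end{document}
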